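\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Acr}{\mathbb{A}_{\mathrm{cris}}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
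\newcommand{\tPi}{\widetilde{\Pi}}
\newcommand{\anom}{\mathrm{anom}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\unit}[1]{\vspace{.5em}\noindent{\bf #1}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{setting}[lem]{Setting}

\title{An Ax--Schanuel theorem for Tate-linear varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an Ax--Schanuel theorem for the central leaves of $\Ag$ in characteristic $p$: a Zariski dense intersection of an algebraic subvariety with a Tate-linear formal subvariety has the dimension predicted by $p$-adic monodromy. In particular, the Zariski closure of any Tate-linear formal subvariety is Tate-linear along every branch at every point, which strengthens a recent theorem of Grammatica. We also show that the locus of excess intersections is Zariski closed, and we determine the algebraic relations among the Serre--Tate coordinates on a subvariety of the ordinary locus.
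\end{abstract}

\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$ and a central leaf $C\subseteq\Ag$ over $k$. For $x\in C(k)$, Chai and Oort \cite{CO,Ch2} give the completion $C^{/x}$ a structure which resembles that of a nilmanifold, and which is the Serre--Tate formal torus when $x$ is ordinary. The linear subspaces for this structure are the Tate-linear formal subvarieties $V(\fb)$, indexed by Dieudonn\'e--Lie algebras $\fb$. They move in $p$-adic families and need not be algebraic. This paper determines how an algebraic subvariety of $C$ can meet them.

The link between the varieties $V(\fb)$ and the monodromy of the universal isocrystal $\mathcal M$ was found by Chai in the ordinary case \cite{Ch1}. On a general leaf, D'Addezio and van Hoften showed that the monodromy group of $\mathcal M$ over $V(\fb)$ has Lie algebra contained in $\fb$ \cite[Theorem 6.1.1]{DvH}. Grammatica proved the converse: a smooth formal subvariety whose monodromy Lie algebra lies in $\fb$ is contained in $V(\fb)$ \cite[Theorem 1.1]{Gr}. She deduced that a smooth connected subvariety $Z\subseteq C$ over $\Fpbar$ with one Tate-linear completion $Z^{/x}$ is Tate-linear everywhere \cite[Theorem 1.3]{Gr}, which answers a question of Chai.

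This last result starts from the whole germ $Z^{/x}$. Our main theorem starts from any Zariski dense formal subvariety of $Z$, even a formal arc, and it does not ask for that subvariety to be Tate-linear or smooth. To state it, we first show that every formal subvariety $S\subseteq C^{/x}$ lies in a smallest Tate-linear one, its \emph{hull} $\langle S\rangle$, which is computed by monodromy at the generic point of $S$ (Proposition \ref{hull}). We put
\[
h(S)=\dim\langle S\rangle,\qquad \delta(S)=h(S)-\dim S .
\]
Thus $\delta(S)\ge0$, with equality exactly when $S$ is Tate-linear. If $Z\subseteq C$ is a subvariety, all branches of $Z$ at all points have the same invariants $h$ and $\delta$ (Lemma \ref{branches}). We denote them by $h(Z)$ and $\delta(Z)$.

\begin{thm}[Theorem \ref{AS}]\label{introAS}
Let $S\subseteq C^{/x}$ be a formal subvariety and let $Z\subseteq C$ be its Zariski closure. Then $\delta(Z)\le\delta(S)$.
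\end{thm}

The inequality is optimal. It says that, inside the hull of a branch of $Z$, every Zariski dense component of the intersection of that branch with a Tate-linear formal variety has exactly the expected dimension (Corollary \ref{exact}). The case $\delta(S)=0$ is an Ax--Lindemann theorem.

\begin{thm}[Corollary \ref{AL}]\label{introAL}
Let $Z\subseteq C$ be the Zariski closure of a Tate-linear formal subvariety $S\subseteq C^{/x}$. Then every branch of $Z$ at every point of $Z(k)$ is Tate-linear. In particular the normalization of $Z$ is smooth, and it is unramified over $C$.
\end{thm}

One recovers \cite[Theorem 1.3]{Gr} by taking $S=Z^{/x}$ and looking only at smooth points. The next result controls all Tate-linear formal varieties at all points simultaneously. Call a formal or algebraic subvariety $S$ of $Z$ \emph{anomalous} if $\dim S>0$ and $\delta(S)<\delta(Z)$.

\begin{thm}[Theorem \ref{ZP}]\label{introZP}
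Let $Z\subseteq C$ be a closed subvariety, and let $Z^\anom$ be the set of points $x\in Z(k)$ such that $Z^{/x}$ contains an anomalous formal subvariety.
\begin{enumerate}
\item The set $Z^\anom$ is Zariski closed, and it is the union of the anomalous algebraic subvarieties of $Z$.
\item Suppose that $k=\Fpbar$ and that, for some $\ell\ne p$, the geometric $\ell$-adic monodromy group of $Z^\sm$ has simple Lie algebra. Then $Z^\anom\ne Z$. For $x$ in a dense open subset of $Z$, every Tate-linear $V\subseteq\langle Z^{/x}\rangle$ satisfies
\[
\dim(Z^{/x}\cap V)=\max\{0,\ \dim Z+\dim V-h(Z)\}.
\]
\end{enumerate}
\end{thm}

This is an analogue of the structure theorem of Bombieri--Masser--Zannier for tori \cite{BMZ}. In the situation of (2), either $Z$ is Tate-linear or its positive-dimensional Tate-linear subvarieties are not dense. For special subvarieties of the ordinary locus, Jiang obtained statements of this kind from a Mumford--Tate conjecture, which he proved in many cases \cite{Ji}. On the ordinary locus we also get a theorem of Schanuel type.

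\begin{thm}[Theorem \ref{ST}]\label{introST}
Let $k=\Fpbar$, let $x$ be ordinary, and let $q_{ij}$ be the Serre--Tate coordinates at $x$, restricted to a formal subvariety $S$ with Zariski closure $Z$. Then
\[
\trdeg_k k(Z)(q_{ij})\ge h(Z)+\dim S.
\]
If $S$ is a branch of $Z$, then multiplicatively independent monomials in the $q_{ij}$ are algebraically independent over $k(Z)$.
\end{thm}

In characteristic $0$ the models for these results are the theorems of Ax \cite{Ax}, Mok--Pila--Tsimerman \cite{MPT} and Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN}. In characteristic $p$, Voloch proved the transcendence of the Tate parameter \cite{Vo}, Kowalski proved Ax--Schanuel theorems for certain formal maps to commutative algebraic groups \cite{Ko}, and Binyamini--Novikov--Saettone treated the Drinfeld $j$-function \cite{BNS}. A version of Ax's theorem for formal subgroups of algebraic groups is announced in \cite{Green}. Central leaves differ from these settings because $C^{/x}$ is in general not a group: only its perfection is one, and that group is usually non-commutative.

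As in \cite{BCFN}, our inequality is stated in terms of monodromy. We do not prove that the hull of a branch of $Z$ is algebraic. For ordinary $Z$ this is part of Jiang's log Ax--Lindemann conjecture \cite{Ji}, which goes in the direction opposite to Theorem \ref{introAL}. None of our results depends on it.

\unit{An idea of the proof.} A $p$-divisible group over a separably closed field $E\supseteq k$ becomes constant up to isogeny over the perfect closure of $E$. Its descent datum generates a nilpotent Lie algebra $\fu_E$. When we pass from the function field of $Z$ to that of $S$, two numbers drop: the degree of $\fu_E$ and the $p$-degree $\log_p[E:E^p]$. Theorem \ref{introAS} says that the second drops at least as much as the first.

We remove the monodromy one simple abelian quotient at a time. Let $F$ be the smallest extension of $E$ which kills the quotient. It lies in the (separably closed) function field of $S$, so its largest perfect subfield is $k$. A Picard--Vessiot argument then shows that, up to a finite extension, $F/E$ is a torsor under a Tate module. Hence the $p$-degree drops by exactly the degree of the quotient. A second argument, with crystalline periods, shows that $F$ kills no other part of the monodromy, and we can repeat the step.

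The absence of new constants is also the mechanism in \cite{Ax} and \cite{BCFN}. Hasse derivatives are used for Ax--Schanuel problems in \cite{Ko,BNS}, and Picard--Vessiot theory with infinitesimal Galois groups is developed in \cite{Ma}. The description of crystals by descent from the perfection is due to Drinfeld \cite{Dr2}, and it is applied to Tate-linear varieties in \cite{DvH,Gr}.

\unit{Organization of the paper.} Section \ref{secTL} collects what we need about Tate-linear varieties and period rings. Section \ref{secfields} proves the main inequality for extensions of fields. In Section \ref{secgeom} we translate it into geometry and prove the four theorems above.

\unit{Notation and conventions.} (1) The prime $p$ is arbitrary, $K=W(k)[1/p]$, and $\Ag$ carries a fine level structure prime to $p$. For an $\mathbb F_p$-algebra $R$ we write $R_\infty$ for its colimit along Frobenius. The separable closure of a field $E$ is $E^s$.

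(2) Varieties are integral. A formal subvariety is a closed formal subscheme $S=\Spf\cO_S$ with $\cO_S$ a domain. A branch of $Z$ at $x$ is an irreducible component of $Z^{/x}$.

(3) A $\varphi$-module is a finite-dimensional $K$-vector space with a Frobenius-linear bijection $\varphi$. Its degree is minus the sum of its slopes. For a $p$-divisible group $\HH$ over $k$, the covariant rational Dieudonn\'e module $D(\HH)$ has slopes in $[-1,0]$ and degree $\dim\HH$. We write $T_p\HH$ for the Tate module, an affine group scheme, and $\widetilde\HH=T_p\HH[1/p]$.

(4) A Dieudonn\'e--Lie algebra is a $\varphi$-module with slopes in $[-1,0)$ and a $\varphi$-equivariant bracket. It is nilpotent. \emph{Subalgebras are always $\varphi$-stable.}

\section{Tate-linear varieties and period rings}\label{secTL}

\subsection{Tate-linear formal varieties}

The following constructions and facts are due to Chai--Oort \cite{CO,Ch2} and D'Addezio--van Hoften \cite[Sections 4--6]{DvH}. They are collected in \cite[Section 2]{Gr}.

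\begin{setting}\label{setting}
Let $\YY$ be a $p$-divisible group over $k$, and let $\fa\subseteq\End(D(\YY))$ be the part of negative slope. The connected internal Hom $p$-divisible group $\cH$ of $\YY$ corresponds to a lattice $\fa^+\subseteq\fa$. The exponential identifies $\widetilde\cH(R)$ with the group $\tPi(\fa)(R)$ of self-quasi-isogenies of $\YY_R$ which are the identity over $R_{\mathrm{red}}$. A subalgebra $\fb\subseteq\fa$ gives a lattice $\fb^+=\fb\cap\fa^+$, a $p$-divisible subgroup $\cH_\fb\subseteq\cH$, and closed subgroups
\[
\tPi(\fb)=\exp(\widetilde\cH_\fb),\qquad \Pi(\fb)=\tPi(\fb)\cap\underline{\Aut}(\YY).
\]
The Tate-linear formal varieties are the quotients $V(\fb)=\tPi(\fb)/\Pi(\fb)$. They have these properties.
\begin{enumerate}
\item[(T1)] We have $V(\fa)=\Spf\cO$ for a power series ring $(\cO,\fm)$, and $V(\fb)=\Spf\cO/I_\fb$ is smooth of dimension $\deg\fb$. The torsor $\tPi(\fb)\to V(\fb)$ is the $\fm$-adic completion of $\Spec(\cO/I_\fb)_\infty\to\Spec\cO/I_\fb$.
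\item[(T2)] Call a $p$-divisible group $\XX$ over $R$ sustained if the scheme of isomorphisms $\YY_R\to\XX$ is a torsor under the profinite group scheme $\underline{\Aut}(\YY)$. Then $V(\fa)(R)$ classifies sustained $\XX$ with a quasi-isogeny $\rho:\YY_R\to\XX$ which is an isomorphism over $R_{\mathrm{red}}$.
\item[(T3)] The universal $\XX$ is defined over $\cO$. There is an isomorphism $\iota:\YY_{\cO_\infty}\to\XX_{\cO_\infty}$ such that $u_n=\rho^{-1}\iota\in\tPi(\fa)(\cO_\infty/\fm^n\cO_\infty)$ is the tautological point given by (T1).
\item[(T4)] If $\YY$ is the $p$-divisible group at $x\in C(k)$, then the universal $p$-divisible group over $C$ is sustained, and $C^{/x}$ is a Tate-linear formal subvariety of $V(\fa)$.
\end{enumerate}
\end{setting}

\begin{lem}\label{permanence}
Let $R\to R'$ be injective, or surjective with nilpotent kernel. An element of $\tPi(\fa)(R)$ whose image lies in $\tPi(\fb)(R')$ belongs to $\tPi(\fb)(R)$.
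\end{lem}
\begin{proof}
Put $\HH=\cH/\cH_\fb$, so that $\widetilde\cH_\fb$ is the kernel of $\widetilde\cH\to\widetilde\HH$. The map $\widetilde\HH(R)\to\widetilde\HH(R')$ is injective. In the first case this holds because $\widetilde\HH$ is an affine formal scheme, and in the second by rigidity of quasi-homomorphisms.
\end{proof}

The next lemma is used only in Subsection \ref{secanom}.

\begin{lem}\label{compact}
Let $\cB_h$ be the set of subalgebras of $\fa$ of degree at most $h$.
\begin{enumerate}
\item For each $n$, the set of submodules $\fb^+/p^n\subseteq\fa^+/p^n$ with $\fb\in\cB_h$ is finite, and $\cB_h$ is the inverse limit of these sets. Thus $\cB_h$ is profinite.
\item For each $N$, the ideal $I_\fb+\fm^N$ is a locally constant function of $\fb\in\cB_h$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Dieudonn\'e--Manin, the sub-$\varphi$-modules of $\fa$ form a finite union of products of Grassmannians over $p$-adic division algebras. The automorphism group of the Dieudonn\'e module $\fa^+$ has finitely many orbits on them, and it acts on $\fa^+/p^n$ through a finite quotient. This gives the finiteness. A compatible system of such submodules defines a direct summand of $\fa^+$. It comes from an element of $\cB_h$, because being a subalgebra is a $p$-adically closed condition and the degree depends only on $\fb^+/p$.

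(2) Put $V_N=\Spec\cO/\fm^N$, and let $\Sigma$ be its preimage under $\widetilde\cH\simeq\tPi(\fa)\to V(\fa)$. This is an affine scheme, so $\Sigma\subseteq p^{-a}T_p\cH$ for some $a$. The map $p^{-a}T_p\cH\to V(\fa)$ lands in a finite $k$-scheme. Hence it factors through a map $f:\cH[p^n]\to V(\fa)$, where we identify $\cH[p^n]$ with $p^{-a}T_p\cH/p^{n-a}T_p\cH$. The scheme $\Sigma\cap\widetilde\cH_\fb=\Sigma\cap p^{-a}T_p\cH_\fb$ is faithfully flat over $V(\fb)\cap V_N$, and also over $\cH_\fb[p^n]\cap f^{-1}(V_N)$. So $V(\fb)\cap V_N$ is the schematic image of $\cH_\fb[p^n]\cap f^{-1}(V_N)$, which depends only on $\fb^+/p^n$.
\end{proof}

\subsection{Period rings}

Call a $k$-algebra \emph{standard} if it is isomorphic to
\[
R=\Omega[x_1^{1/p^\infty},\dots,x_n^{1/p^\infty}]/(x_1,\dots,x_n)
\]
for a perfect field $\Omega\supseteq k$ and some $n\ge0$. For example, if $\HH$ is connected then $T_p\HH=\Spec\Lambda$ with $\Lambda$ standard and $\Omega=k$. Put $\BB(R)=\Acr(R)[1/p]$.

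The ring $\Acr(R)$ consists of the series $\sum_\alpha a_\alpha e_\alpha$, where $\alpha\in\mathbb Z[1/p]_{\ge0}^n$, where $e_\alpha=\prod_i[x_i]^{\alpha_i}/\lfloor\alpha_i\rfloor!$, and where the coefficients $a_\alpha\in W(\Omega)$ tend to $0$ \cite[2.5]{Dr1}. This description has two immediate consequences.
\begin{enumerate}
\item[(P1)] The map $W(R^\flat)\to\BB(R)$ is injective, where $R^\flat$ is the limit of $R$ along Frobenius.
\item[(P2)] Let $\Lambda$ be standard with residue field $k$, and let $(e_\alpha)$ be the above basis of $\Acr(\Lambda)$. Every element of $\BB(R\otimes_k\Lambda)$ has a unique convergent expansion $\sum b_\alpha e_\alpha$ with $b_\alpha\in\BB(R)$, functorially in $R$. In particular $\BB(R)\otimes_K\BB(\Lambda)\to\BB(R\otimes_k\Lambda)$ is injective.
\end{enumerate}
The Dieudonn\'e functor is fully faithful over standard rings \cite[Theorem A]{SW}. This gives the following, as in \cite[Section 3]{Gr}.
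\begin{enumerate}
\item[(P3)] We have $\widetilde\HH(R)=(D(\HH)\otimes_K\BB(R))^{\varphi=1}$, naturally in $\HH$ and $R$. The logarithm identifies $\tPi(\fb)(R)$ with $(\fb\otimes_K\BB(R))^{\varphi=1}$, endowed with the Baker--Campbell--Hausdorff product.
\end{enumerate}
A \emph{representation} of $\fb$ will mean a $\varphi$-module $M$ with a $\varphi$-equivariant action of $\fb$. The action lowers slopes, so it is nilpotent. By (P3), the group $\tPi(\fb)(R)$ acts on $M\otimes_K\BB(R)$ and commutes with $\varphi$.

\section{Monodromy over imperfect fields}\label{secfields}

\subsection{Cocycles}

\begin{defn}
A field $E\supseteq k$ is \emph{admissible} if $[E:E^p]=p^{d(E)}$ is finite and $\bigcap_nE^{p^n}=k$.
\end{defn}

\begin{lem}\label{admissible}
(1) Finite extensions and separable algebraic extensions of an admissible field are admissible, with the same value of $d$.

(2) Let $A$ be a complete Noetherian local $k$-domain with residue field $k$. Its fraction field $L$ is admissible and $d(L)=\dim A$. The function field of a variety $Z$ is admissible and $d(k(Z))=\dim Z$.
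\end{lem}
\begin{proof}
The statements on $d$ are standard. In (1), the finite purely inseparable case is clear. If $a\in E^s$ is a $p^n$-th power in $E^s$, then its minimal polynomial has coefficients in $E^{p^n}$, which settles the separable case.

In (2), a non-zero element of $\bigcap L^{p^n}$ has order $0$ for every discrete valuation. So it is a unit in the normalization of $A$, which is a Noetherian local ring with residue field $k$. Subtracting its residue gives a non-unit of $\bigcap L^{p^n}$, which must be $0$. Finally, $k(Z)$ embeds in the fraction field of a branch of $Z$.
\end{proof}

For $E$ admissible put $R_E=E_\infty\otimes_EE_\infty$. If $t_1,\dots,t_d$ is a $p$-basis of $E$, then $E_\infty=E\otimes_{k[t]}k[t^{1/p^\infty}]$. Hence $R_E$ is standard, with $x_i^{1/p^n}=t_i^{1/p^n}\otimes1-1\otimes t_i^{1/p^n}$, and so is the triple tensor product. We write $z,z',z''$ for points of $\Spec E_\infty$, with values in a $k$-algebra, which have the same image in $\Spec E$. The points of $\Spec R_E$ are the pairs $(z,z')$.

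\begin{defn}
A \emph{cocycle} over $E$ is an element $c\in\tPi(\fa)(R_E)$ with $c(z,z'')=c(z,z')c(z',z'')$. Its \emph{monodromy algebra} $\fu_E$ is the smallest subalgebra $\fb\subseteq\fa$ such that $\log c\in\fb\otimes_K\BB(R_E)$, or equivalently such that $c\in\tPi(\fb)(R_E)$.
\end{defn}

Cocycles with values in $\widetilde\HH$ are defined in the same way. If $L\supseteq E$ is admissible, then $c$ induces a cocycle over $L$, with monodromy algebra $\fu_L\subseteq\fu_E$.

\begin{lem}\label{invariance}
If $L/E$ is separable or finitely generated, then $\fu_L=\fu_E$.
\end{lem}
\begin{proof}
If $L/E$ is separable, then $E_\infty\otimes_EL\to L_\infty$ is injective, and so is $R_E\to R_L$. If $L/E$ is finite and purely inseparable, then $R_E\to R_L$ is surjective with nilpotent kernel. Lemma \ref{permanence} applies in both cases. A finitely generated extension is a separable one followed by a finite purely inseparable one.
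\end{proof}

The next lemma describes the horizontal sections of the isocrystals attached to $c$.

\begin{lem}\label{horizontal}
Let $c$ be a cocycle over $E$, and let $M$ be a representation of a subalgebra $\fu\supseteq\fu_E$. Suppose that $w\in M\otimes_K\BB(E_\infty)$ satisfies
\[
w(z)=c(z,z')\,w(z')\quad\text{in }M\otimes_K\BB(R_E).
\]
Then $w\in M$ and $\fu_E\,w=0$.
\end{lem}
\begin{proof}
Let $H$ be the $K$-vector space of solutions. Suppose first that $M=K$ with the trivial action, and scale $w$ so that it lies in $W(E_\infty)$. By (P1), each Witt coordinate $a$ of $w$ has equal images under the two maps $E_\infty\to R_E^\flat$. This means that $a^{1/p^n}\in E$ for all $n$, so $a\in k$. Thus $H=K$ in this case. A general $M$ has a $\fu$-stable full flag of subspaces with trivial graded pieces, so $\dim H\le\dim M$.

As $c$ commutes with $\varphi$, the space $H$ is a $\varphi$-module. Its inclusion in $M\otimes\BB(E_\infty)$ is a $\varphi$-invariant element of $\operatorname{Hom}(H,M)\otimes_KW(E_\infty)[1/p]$. Since $k$ is algebraically closed, such elements lie in $\operatorname{Hom}(H,M)$ by Dieudonn\'e--Manin. Hence $H\subseteq M$, and the equation says that $c$ fixes $H$ pointwise. The annihilator $\fb\subseteq\fu$ of $H$ is then a subalgebra with $\log c\in\fb\otimes\BB(R_E)$, so it contains $\fu_E$.
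\end{proof}

\subsection{Killing an abelian quotient}

\begin{prop}\label{torsor}
Let $E\subseteq L$ be admissible fields, and let $\HH$ be a connected $p$-divisible group over $k$ with $D(\HH)$ simple. Let $\xi\in\widetilde\HH(R_E)$ be a non-zero cocycle which vanishes over $L$. Then there are admissible fields $E\subseteq E'\subseteq F\subseteq L\cap E_\infty$, with $E'/E$ finite, such that:
\begin{enumerate}
\item $\xi$ vanishes over $F$;
\item $\Spec F\to\Spec E'$ is a torsor under $T_p\HH'$, for some $\HH'$ isogenous to $\HH$;
\item $F$ has a $p$-basis contained in $E'$, and $d(F)=d(E)-\dim\HH$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the field $F$.} After scaling the lattice $T_p\HH\subseteq\widetilde\HH$, we may assume that $\xi$ takes values in $T=T_p\HH=\Spec\Lambda$. Faithfully flat descent gives a $T$-torsor $P\to\Spec E$ and a point $s\in P(E_\infty)$ with $s(z')=s(z)+\xi(z,z')$. Let $F$ be the image of $s^*:\cO(P)\to E_\infty$. It is a field, because it is a domain algebraic over $E$.

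The cocycle $\xi$ vanishes over an extension $L'$ of $E$ exactly when $f\otimes1=1\otimes f$ in $L'_\infty\otimes_{L'}L'_\infty$ for all $f\in F$, that is, when $F\subseteq L'$. This gives (1), as well as $F\subseteq L$ and $F\ne E$. Since $\Spec F$ is closed in $P$, we have a closed immersion
\begin{equation}\label{immersion}
\Spec(F\otimes_EF)\hookrightarrow\Spec F\times_kT,\qquad (z,z')\mapsto(z,\xi(z,z')).
\end{equation}

\emph{Step 2: a $p$-basis of $F$.} Put $r=\dim\HH$. As $\HH$ is connected, $T$ is the limit of the kernels of the Frobenius maps $\HH^{(p^{-n})}\to\HH$. So $\Lambda$ is the union of the Hopf subalgebras
\[
\Lambda_n=k[x_1^{1/p^n},\dots,x_r^{1/p^n}]/(x_1,\dots,x_r).
\]
Let $P_n$ be the corresponding quotients of $P$. Then $\cO(P_{n+1})$ is finite flat of rank $p^r$ over $\cO(P_n)$, and $\cO(P_n)=E\cdot\cO(P_{n+1})^p$. Both facts can be checked over $E_\infty$, where $P$ is trivial. The images $E_n\subseteq F$ of the rings $\cO(P_n)$ are therefore finite extensions of $E_0=E$, with union $F$, such that
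\[
E_n=E\cdot E_{n+1}^p,\qquad [E_{n+1}:E_n]=p^{r_n},\quad r_n\le r.
\]
The $p$-th powers of a basis of $E_{n+2}/E_{n+1}$ span $E_{n+1}/E_n$, so $r_n\le r_{n+1}$. Choose $m$ such that $r_n=r_m$ for all $n\ge m$. Since $F\ne E$ we have $r_m>0$. Put $E'=E_m$ and $e=d(E)-r_m$, and note that $F\ne E'$.

As $d(E_{n+1})=d(E)$, we have $[E_n:E_{n+1}^p]=p^e$ for $n\ge m$. Choose $t_1,\dots,t_e\in E'$ which generate $E'$ over $E_{m+1}^p$. For all $n\ge m$ we get
\begin{equation}\label{tower}
E_n=E'\cdot E_{n+1}^p=E_{n+1}^p[t].
\end{equation}
Comparing degrees, the monomials $t^\alpha$ with $0\le\alpha_i<p$ form a basis of $E_n$ over $E_{n+1}^p$. Taking the union over $n$, we see that $t$ is a $p$-basis of $F$. So $d(F)=d(E)-r_m$, and $F$ is admissible because it lies in $L$.

\emph{Step 3: Hasse derivatives.} Let $\theta=\sum_\alpha\theta_\alpha\tau^\alpha:F\to F[\![\tau_1,\dots,\tau_e]\!]$ be the Taylor expansion with respect to $t$. Modulo $(\tau_1^{p^j},\dots,\tau_e^{p^j})$, it is the $F^{p^j}$-algebra homomorphism with $t_i\mapsto t_i+\tau_i$. The elements fixed by $\theta$ are those of $\bigcap F^{p^j}=k$. Iterating \eqref{tower} gives $E'=E_{m+j}^{p^j}[t]$ for every $j$, so $\theta(E')\subseteq E'[\![\tau]\!]$. Hence $\theta\otimes\theta$ defines a ring homomorphism
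\[
\Theta:F\otimes_{E'}F\to(F\otimes_{E'}F)[\![\tau]\!]
\]
whose constant term is the identity.

By \eqref{immersion} we have an $F$-linear surjection $\pi:F\otimes_k\Lambda\to F\otimes_{E'}F$. Every element of $\Lambda$ is a $p^j$-th power for all $j$, so $\Theta$ fixes $\pi(1\otimes\Lambda)$. It follows that $I=\ker\pi$ is stable under the operators $\theta_\alpha\otimes1$.

We claim that $I=F\otimes_kJ$, where $J=I\cap\Lambda$. If not, there is a non-zero element $\sum a_i\otimes f_i\in I$ with the $f_i$ linearly independent over $k$ modulo $J$. Choose one with the fewest terms and with $a_1=1$. Applying $\theta_\alpha\otimes1$ with $\alpha\ne0$ gives an element with fewer terms, so $\theta_\alpha(a_i)=0$ for all $i$. Thus all $a_i$ lie in $k$, which contradicts the independence of the $f_i$ modulo $J$.

\emph{Step 4: the torsor.} Put $Q=\Spec\Lambda/J\subseteq T$. By the claim, \eqref{immersion} induces an isomorphism $\Spec(F\otimes_{E'}F)\simeq\Spec F\times Q$. So $(z,\xi(z,z'),\xi(z',z''))$ identifies the triple fibre product with $\Spec F\times Q\times Q$, and the cocycle identity shows that $Q$ is a subgroup scheme. It is non-trivial because $F\ne E'$.

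The Dieudonn\'e modules of the images of $Q$ in the groups $\HH[p^n]$ form a surjective system. Its limit is a non-zero Dieudonn\'e submodule of that of $\HH$, and it is a lattice because $D(\HH)$ is simple. Therefore $Q=T_p\HH'$ for an isogeny $\HH'\to\HH$.

Now repeat Steps 1 and 2 with $(E',\HH')$ in place of $(E,\HH)$. The new torsor $P'$ is a closed subscheme of $P_{E'}$, so the field $F$ is unchanged. The closed immersion $\Spec F\to P'$ becomes an isomorphism after base change to $F$, so it is an isomorphism. This proves (2). It also shows that all the new exponents $r_n$ are equal to $r$. Hence $d(F)=d(E')-r=d(E)-r$, which completes (3).
\end{proof}

The following Galois correspondence is what allows us to handle non-commutative monodromy.

\begin{prop}\label{galois}
Let $E\subseteq F\subseteq E_\infty$ be admissible fields. Suppose that $F$ has a $p$-basis contained in $E$, and that $\Spec F\to\Spec E$ is a torsor under $T=T_p\HH$ with $\HH$ connected. Then for every cocycle $c$ over $E$, the subalgebra $\fu_F$ is an ideal of $\fu_E$, and the $\varphi$-module $\fu_E/\fu_F$ is a quotient of $D(\HH)$.
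\end{prop}
\begin{proof}
Write $T=\Spec\Lambda$, and let $t$ be the given $p$-basis. We have $E_\infty=F\otimes_{k[t]}k[t^{1/p^\infty}]$, and $T$ acts on $\Spec F$ over $k[t]$. So the action lifts to $\Spec E_\infty$, and we write it as $z\mapsto z+q$. The map
\[
\Spec R_F\times T\to\Spec R_E,\qquad(z,z',q)\mapsto(z,z'+q)
\]
is an isomorphism. Put $\gamma(z,q)=c(z,z+q)$, an element of $\tPi(\fu_E)(E_\infty\otimes_k\Lambda)$. On $\Spec R_F\times T$ the cocycle identity gives
\begin{equation}\label{square}
c(z,z'+q)=c(z,z')\,\gamma(z',q)=\gamma(z,q)\,c(z+q,z'+q).
\end{equation}
Here $c(z,z')$ and $c(z+q,z'+q)$ lie in $\tPi(\fu_F)$.

Let $\mathcal U$ be the enveloping algebra of $\fu_E$, graded by slopes, and put
\[
M=\mathcal U/(\mathcal U\fu_F+\mathcal U_{<-1}).
\]
This is a finite-dimensional representation of $\fu_E$, generated by the class $v_0$ of $1$. The slopes of $\fu_E$ are at least $-1$, so the Poincar\'e--Birkhoff--Witt theorem shows that the annihilator of $v_0$ in $\fu_E$ is $\fu_F$. Let $M_0\subseteq M$ be the sub-$\varphi$-module of vectors killed by $\fu_F$.

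For $v\in M_0$ put $w(z,q)=\gamma(z,q)v$. By \eqref{square} we have $w(z,q)=c(z,z')w(z',q)$. Expand $w=\sum w_\alpha(z)e_\alpha(q)$ as in (P2). Each $w_\alpha$ satisfies the equation of Lemma \ref{horizontal} over $F$, so $w_\alpha\in M_0$. Thus $\gamma$ preserves $M_0$, and acts on it by an element $\sigma(q)\in\End(M_0)\otimes\BB(\Lambda)$ which does not depend on $z$.

By \eqref{square} again, $c$ preserves $M_0\otimes\BB(R_E)$. The stabilizer of $M_0$ in $\fu_E$ is a subalgebra, so by minimality it is all of $\fu_E$. Since $v_0\in M_0$, we get $M_0=M$. Hence $\fu_F$ is the kernel of $\fu_E\to\End(M)$, and in particular it is an ideal. Moreover $c(z,z'+q)$ acts on $M$ by $\sigma(q)$. So the image of $\log c$ modulo $\fu_F$ is the pullback of
\[
\lambda=\log\sigma\in\big((\fu_E/\fu_F)\otimes\BB(\Lambda)\big)^{\varphi=1}.
\]
The cocycle identity for $(z,z+q,z+q+q')$ reads $\sigma(q+q')=\sigma(q)\sigma(q')$. As $T$ is commutative, this gives
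\begin{equation}\label{additive}
[\lambda(q),\lambda(q')]=0,\qquad\lambda(q+q')=\lambda(q)+\lambda(q').
\end{equation}

Let $\fc\subseteq\fu_E/\fu_F$ be the smallest $K$-subspace with $\lambda\in\fc\otimes\BB(\Lambda)$. It is $\varphi$-stable because $\varphi\lambda=\lambda$. By the first identity of \eqref{additive} and the injectivity in (P2), we have $[\fc,\fc]=0$. So the preimage of $\fc$ in $\fu_E$ is a subalgebra, and minimality gives $\fc=\fu_E/\fu_F$.

Write $\fc=D(\HH_1)$. By (P3) and the second identity of \eqref{additive}, $\lambda$ is a homomorphism $T_p\HH\to\widetilde\HH_1$. Some multiple $p^a\lambda$ lands in $T_p\HH_1$. Reducing modulo the powers of $p$, we see that it comes from a homomorphism $\HH\to\HH_1$. Let $j:D(\HH)\to\fc$ be the induced map. By naturality in (P3) we have $\lambda\in j(D(\HH))\otimes\BB(\Lambda)$, so $j$ is surjective.
\end{proof}

\subsection{The main inequality}

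\begin{thm}\label{fields}
Let $E\subseteq L$ be admissible fields with $L=E\cdot L^p$. For every cocycle over $E$ we have
\[
\deg\fu_E-\deg\fu_L\le d(E)-d(L).
\]
\end{thm}
\begin{proof}
A $p$-basis of $E$ generates $L$ over $L^p$, so the right-hand side is non-negative. We argue by induction on $\dim\fu_E$, and we may assume that $\fu_L\ne\fu_E$.

As $\fu_E$ is nilpotent, we have $\fu_L+[\fu_E,\fu_E]\ne\fu_E$. Choose a maximal proper sub-$\varphi$-module $\fn\subseteq\fu_E$ containing this sum, and write $\fu_E/\fn=D(\HH)$. By (P3), the image $\xi$ of $\log c$ modulo $\fn$ is a cocycle in $\widetilde\HH(R_E)$. It is non-zero by minimality of $\fu_E$, and it vanishes over $L$. Let $E'\subseteq F$ be given by Proposition \ref{torsor}.

We have $\fu_{E'}=\fu_E$ by Lemma \ref{invariance}, and $\fu_F\subseteq\fn$ because $\xi$ vanishes over $F$. Proposition \ref{galois}, applied to $F/E'$, gives $\dim\fu_E/\fu_F\le\dim\fu_E/\fn$. Hence $\fu_F=\fn$, and
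\[
\deg\fu_E-\deg\fu_F=\dim\HH=d(E)-d(F).
\]
We conclude by applying the induction hypothesis to $F\subseteq L$.
\end{proof}

\section{Zariski closures and intersections}\label{secgeom}

\subsection{Hulls and the Ax--Schanuel theorem}

In Setting \ref{setting}, the formula $c(z,z')=\iota(z)^{-1}\iota(z')$ defines an element of $\Pi(\fa)(\cO_\infty\otimes_\cO\cO_\infty)$. The quasi-isogeny $\rho$ is defined over $\cO/\fm^n$, so (T3) gives
\begin{equation}\label{coboundary}
c(z,z')\equiv u_n(z)^{-1}u_n(z')\pmod{\fm^n}.
\end{equation}
If $S\subseteq V(\fa)$ is a formal subvariety, then $c$ induces a cocycle over the fraction field $L$ of $\cO_S$. We write $\fu_S=\fu_L$. The following is a version of \cite[Theorem 1.1]{Gr} which allows singularities.

\begin{prop}\label{hull}
We have $S\subseteq V(\fb)$ if and only if $\fu_S\subseteq\fb$. Thus $\langle S\rangle=V(\fu_S)$ is the smallest Tate-linear formal variety containing $S$, and $h(S)=\deg\fu_S$.
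\end{prop}
\begin{proof}
Put $A=\cO/I_\fb$. By (T1) and \eqref{coboundary}, the restriction of $c$ to $A_\infty\otimes_AA_\infty$ lies in the closed subscheme $\Pi(\fb)$ modulo every $\fm^n$. This ring is free over $A$, hence $\fm$-adically separated. So the restriction lies in $\Pi(\fb)$, which proves that $S\subseteq V(\fb)$ implies $\fu_S\subseteq\fb$.

Conversely, suppose that $\fu_S\subseteq\fb$. We may assume that $\dim S>0$. Choose a discrete valuation ring $N$ with fraction field $L$ which dominates $\cO_S$. Let $\varpi$ be a uniformizer and $\kappa$ the residue field. By flatness, $N_\infty\otimes_NN_\infty$ embeds in $R_L$. Hence $c\in\tPi(\fb)(N_\infty\otimes_NN_\infty)$ by Lemma \ref{permanence}.

Now pass to the quotient $\kappa_\infty\otimes_\kappa(N_\infty/\varpi)$ and use \eqref{coboundary} with $n=1$. The factor $u_1(z)$ is trivial, because $\kappa_\infty$ is reduced. So $u_1(z')$ lies in $\tPi(\fb)$. Lemma \ref{permanence} gives first $u_1\in\tPi(\fb)(N_\infty/\varpi)$, and then $u_n\in\tPi(\fb)(N_\infty/\varpi^n)$ for all $n$. Therefore $I_\fb$ maps into $\bigcap_n\varpi^nN_\infty=0$, which means that $S\subseteq V(\fb)$.
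\end{proof}

Let $\XX$ be any $p$-divisible group over an admissible field $E$. Choose a $p$-divisible group $\YY$ over $k$ and a quasi-isogeny $\iota:\YY_{\overline E}\to\XX_{\overline E}$. Since $\overline E=(E^s)_\infty$, the formula $\iota(z)^{-1}\iota(z')$ defines a cocycle over $E^s$. Two choices of $(\YY,\iota)$ differ by a quasi-isogeny defined over $k$, so the number
\[
h(\XX/E)=\deg\fu_{E^s}
\]
is well defined. By Lemma \ref{invariance}, it does not change under separable or finitely generated extensions of admissible fields. For a formal subvariety $S\subseteq C^{/x}$ with fraction field $L$, it follows that $h(S)=h(\XX/L)$, where $\XX$ is the universal $p$-divisible group. For a subvariety $Z\subseteq C$ we define $h(Z)=h(\XX/k(Z))$ and $\delta(Z)=h(Z)-\dim Z$.

\begin{lem}\label{branches}
Every branch $S$ of $Z$ satisfies $h(S)=h(Z)$ and $\delta(S)=\delta(Z)$.
\end{lem}
\begin{proof}
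As $Z$ is excellent, $\dim S=\dim Z$ and the fraction field of $\cO_S$ is separable over $k(Z)$.
\end{proof}

\begin{thm}\label{AS}
Let $\XX$ be a $p$-divisible group over a variety $Z$. Let $S\subseteq Z^{/x}$ be a Zariski dense formal subvariety, with fraction field $L$. Then
\[
h(\XX/k(Z))-h(\XX/L)\le\dim Z-\dim S.
\]
In particular, if $Z\subseteq C$ is the Zariski closure of a formal subvariety $S\subseteq C^{/x}$, then $\delta(Z)\le\delta(S)$.
\end{thm}
\begin{proof}
Density means that $k(Z)\subseteq L$. If $y_1,\dots,y_n$ generate the maximal ideal of $\cO_{Z,x}$, then $\cO_S$ is a quotient of $k[\![y_1,\dots,y_n]\!]$, so $\cO_S=\cO_S^p[y_1,\dots,y_n]$. Hence $L=k(Z)\cdot L^p$, and also $L^s=k(Z)\cdot(L^s)^p$. Apply Theorem \ref{fields} to $k(Z)^s\subseteq L^s$, using Lemma \ref{admissible} to compute the $p$-degrees.
\end{proof}

\begin{cor}\label{exact}
Let $Z'$ be a branch of a subvariety $Z\subseteq C$, and let $V\subseteq\langle Z'\rangle$ be Tate-linear. If a component $S$ of $Z'\cap V$ is Zariski dense in $Z$, then $\dim S=\dim Z+\dim V-h(Z)$ and $\langle S\rangle=V$.
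\end{cor}
\begin{proof}
The variety $V$ is cut out in $\langle Z'\rangle$ by $h(Z)-\dim V$ equations, so $\dim S\ge\dim V-\delta(Z)$. On the other hand, Theorem \ref{AS} gives $\dim S\le h(S)-\delta(Z)\le\dim V-\delta(Z)$.
\end{proof}

\begin{cor}\label{AL}
If $Z\subseteq C$ is the Zariski closure of a Tate-linear formal subvariety, then all branches of $Z$ are Tate-linear. The normalization of $Z$ is smooth, and it is unramified over $C$.
\end{cor}
\begin{proof}
Theorem \ref{AS} gives $\delta(Z)\le0$. By Lemma \ref{branches}, every branch is equal to its hull, and in particular it is smooth. The completions of the normalization of $Z$ are the normalizations of the branches, hence the branches themselves.
\end{proof}

\subsection{The anomalous locus}\label{secanom}

Let $B$ be a $k$-scheme of finite type and let $\cZ\subseteq C\times B$ be locally closed. For a geometric point $z=(x,b)\in\cZ(\Omega)$, write $\cZ^{/z}\subseteq C_\Omega^{/x}$ for the completion of the fibre $\cZ_b$. For integers $e\ge1$ and $h$, let $\cZ(e,h)$ be the collection of those $z$ such that $\cZ^{/z}$ contains a formal subvariety $S$ with $\dim S\ge e$ and $h(S)\le h$.

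\begin{prop}\label{closed}
The collection $\cZ(e,h)$ consists of the geometric points of a closed subset of $\cZ$.
\end{prop}
\begin{proof}
Fix $\YY$ as in (T4), and let $\mathrm{Ig}\to\cZ$ be the scheme of isomorphisms $\YY\to\XX$. It is integral and surjective over $\cZ$. A lift of $z$ to $\mathrm{Ig}(\Omega)$ embeds $\cZ^{/z}$ in $V(\fa)_\Omega$. By Dieudonn\'e--Manin, $\fa$ acquires no new subalgebras over $\Omega$. So $z\in\cZ(e,h)$ if and only if
\begin{equation}\label{dimcond}
\dim\big(\cZ^{/z}\cap V(\fb)_\Omega\big)\ge e
\end{equation}
for some lift of $z$ and some $\fb\in\cB_h$. Let $l_N$ be the length of the local ring of this intersection modulo the $N$-th power of its maximal ideal. By the Hilbert--Samuel theorem and Noether normalization of the associated graded ring, \eqref{dimcond} holds if and only if $l_N\ge\binom{N+e-1}{e}$ for all $N$.

Consider the subscheme of $\cZ\times_B\cZ$ defined by the $N$-th power of the ideal of the diagonal. Let $\Delta_N$ be its pullback to $\mathrm{Ig}$ along the first projection. Then $\Delta_N$ is finite over $\mathrm{Ig}$, and it is a nilpotent thickening of $\mathrm{Ig}$. The pullback of $\XX$ along the second projection is a sustained deformation of $\YY_{\mathrm{Ig}}$, so (T2) gives a map $\Delta_N\to\Spec\cO/\fm^N$. The numbers $l_N$ are the lengths of the fibres, over $\mathrm{Ig}$, of the preimage of $V(\fb)$. They are therefore upper semicontinuous on $\mathrm{Ig}$. By Lemma \ref{compact}, this preimage is a locally constant function of $\fb$.

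Regard $\cB_h$ as a profinite $k$-scheme. We have shown that the $N$-th inequality defines a closed subset $\Gamma_N\subseteq\mathrm{Ig}\times\cB_h$. The projection $\mathrm{Ig}\times\cB_h\to\cZ$ is integral. So the image of $\bigcap_N\Gamma_N$ is closed, and its geometric points are those of $\cZ(e,h)$.
\end{proof}

\begin{rem}
The images of the sets $\Gamma_1\cap\dots\cap\Gamma_N$ form a decreasing sequence of closed subsets of $\cZ$. Their intersection is $\cZ(e,h)$, because the projection has quasi-compact fibres, and the sequence stabilizes. Take $h=e$, and suppose that the fibres of $\cZ\to B$ are varieties of dimension $e$. We find an integer $N$, depending only on the family, such that a fibre which agrees with a Tate-linear formal variety of dimension $e$ modulo $\fm^N$ at one point has all its branches Tate-linear.
\end{rem}

For the second half of Theorem \ref{introZP} we use known results on global monodromy. Let $Y\subseteq C$ be a smooth subvariety over $\Fpbar$ and let $y\in Y(\Fpbar)$. Let $G_\ell(Y)$ be the algebraic geometric $\ell$-adic monodromy group of the universal abelian scheme over $Y$. Let $G^\dagger(Y,y)$ be the monodromy group of its overconvergent isocrystal, which is semisimple.
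\begin{enumerate}
\item[(M1)] We have $\dim G^\dagger(Y,y)=\dim G_\ell(Y)$, by independence of $\ell$ for pure compatible systems \cite{DA1}.
\item[(M2)] The monodromy group $G(\mathcal M_{Y^{/y}})$ is the unipotent radical of the stabilizer in $G^\dagger(Y,y)$ of the slope filtration (\cite{DA2} and \cite[Theorem II]{DvH}).
\item[(M3)] The hull of $Y^{/y}$ is $V(\operatorname{Lie}G(\mathcal M_{Y^{/y}}))$ (\cite[Theorem 1.1]{Gr} and \cite[Theorem 6.1.1]{DvH}).
\item[(M4)] Consider a lisse $\ell$-adic sheaf on a smooth family with geometrically connected fibres over a normal variety. Over a dense open subset of the base, the monodromy groups of the geometric fibres are conjugate to that of the geometric generic fibre \cite[Theorem 8.18.2]{Ka}.
\end{enumerate}
By (M1)--(M3), we have $h(Y)=0$ if $G_\ell(Y)$ is finite. Likewise, if $Y\subseteq Y'$ are smooth and $\dim G_\ell(Y)=\dim G_\ell(Y')$, then $h(Y)=h(Y')$.

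\begin{thm}\label{ZP}
Let $Z\subseteq C$ be a closed subvariety.
\begin{enumerate}
\item The set $Z^\anom$ is closed, and it is the union of the anomalous algebraic subvarieties of $Z$. If $x\in Z^\sm(k)\setminus Z^\anom$ and $V\subseteq\langle Z^{/x}\rangle$ is Tate-linear, then $\dim(Z^{/x}\cap V)=\max\{0,\dim V-\delta(Z)\}$.
\item Suppose that $k=\Fpbar$ and $Z^\anom=Z$. Then a single algebraic family of anomalous subvarieties covers a dense subset of $Z$. Moreover, the Lie algebra of $G_\ell(Z^\sm)$ is not simple for any $\ell\ne p$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The set $Z^\anom$ is the union of the sets $Z(e,e+\delta(Z)-1)$ for $1\le e\le\dim Z$, so it is closed by Proposition \ref{closed}. The Zariski closure of an anomalous formal subvariety is anomalous by Theorem \ref{AS}. The branches of an anomalous algebraic subvariety are anomalous by Lemma \ref{branches}.

As in Corollary \ref{exact}, every component $S$ of $Z^{/x}\cap V$ has dimension at least $\dim V-\delta(Z)$. If $\dim S>0$ and $x\notin Z^\anom$, then $\delta(Z)\le\delta(S)\le\dim V-\dim S$. This proves the formula.

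(2) One of the closed sets used in (1) is all of $Z$. It then contains a geometric generic point $\eta\in Z(\Omega)$, where $\Omega=\overline{k(Z)}$. Theorem \ref{AS} over $\Omega$ gives a subvariety $Y\subseteq Z_\Omega$ through $\eta$ with $\dim Y>0$ and $\delta(Y)<\delta(Z)$. Spread out a dense open subset of $Y$ to a smooth family $\cY\subseteq Z^\sm\times B$ with geometrically connected fibres, over a smooth $k$-variety $B$. The map $\cY\to Z$ is dominant because $\eta\in Y$.

The closed set $\cY(\dim Y,h(Y))$ contains the generic fibre, so it is all of $\cY$. Hence $h(\cY_b)\le h(Y)$ for all $b\in B(k)$, and every $\cY_b$ is anomalous. Since $0<\dim\cY_b\le\dim Z$, we obtain
\[
0<h(\cY_b)<h(Z).
\]
By (M1)--(M3), this forces $0<\dim G_\ell(\cY_b)<\dim G_\ell(Z^\sm)$. By (M4), the same inequalities hold for the monodromy group of the geometric generic fibre. That group is normal in the monodromy group of $\cY$, which has finite index in $G_\ell(Z^\sm)$ by dominance. Its Lie algebra is therefore a proper non-zero ideal.
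\end{proof}

\begin{rem}
If $G_\ell(Z^\sm)=\mathrm{Sp}_{2g}$, then $\langle Z^{/x}\rangle=C^{/x}$ by (M1)--(M3). So on a dense open subset, $Z$ meets every Tate-linear formal subvariety of $C^{/x}$ in the expected dimension. Some hypothesis on the monodromy is needed for $Z^\anom\ne Z$. Indeed, if $Z=Z_1\times Z_2$ with $\dim Z_1>0$ and $\delta(Z_2)>0$, then all the fibres $Z_1\times\{y\}$ are anomalous.
\end{rem}

\subsection{Serre--Tate coordinates}

\begin{thm}\label{ST}
Let $k=\Fpbar$, let $x\in\Ag(k)$ be ordinary, and let $S\subseteq\Ag^{/x}$ be a formal subvariety with Zariski closure $Z$. Let $r$ be the rank of the subgroup of $\cO_S^\times$ generated by the Serre--Tate coordinates $q_{ij}$. Then $r\ge h(S)$ and
\[
\trdeg_k k(Z)(q_{ij})\ge h(Z)+\dim S+\big(r-h(S)\big).
\]
In particular, if $S$ is a branch of $Z$, then $k(Z)(q_{ij})$ has transcendence degree $r$ over $k(Z)$.
\end{thm}
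\begin{proof}
Let $L$ be the fraction field of $\cO_S$, and put $E=k(Z)(q_{ij})\subseteq L$. Over an admissible field, the cocycles with values in $\widetilde{\mu_{p^\infty}}$ form a $\Qp$-vector space. A family of $n$ of them is a cocycle for $\YY=\Qp/\Zp\times\mu_{p^\infty}^n$, and the degree of its monodromy algebra is the dimension of the span of the family. A non-zero element $f$ of the field has a Kummer cocycle $\kappa(f)=(f^{-1/p^n}\otimes f^{1/p^n})_n$.

Let $A$ be the universal abelian variety over $E$. The trivialization $\iota$ of (T3) over $\overline L$ is already defined over $\overline E$, because homomorphisms of $p$-divisible groups do not change under extensions of algebraically closed fields. The resulting cocycle over $E^s$ is a family $(c_{ij})$ of cocycles with values in $\widetilde{\mu_{p^\infty}}$. Let $P$ be its span, and let $Q$ be the span of the $\kappa(q_{ij})$ over $E^s$. We check four facts.

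(a) \emph{We have $\dim P=h(Z)$.} This holds because $E/k(Z)$ is finitely generated.

(b) \emph{The spaces $P$ and $Q$ have the same image over $L^s$, of dimension $h(S)$.} In Serre--Tate coordinates, $\tPi(\fa)\to V(\fa)$ is the projection from the universal cover of a formal torus, up to a sign convention. So \eqref{coboundary} gives $c_{ij}=\pm\kappa(q_{ij})$ over $\cO$, and hence over $L$.

(c) \emph{We have $\dim Q=r$.} The group generated by the $q_{ij}$ consists of units with residue $1$. It is therefore torsion-free and embeds in $E^\times/k^\times$. Let $f_1,\dots,f_r$ be a basis, and suppose that $\sum a_i\kappa(f_i)=0$ with $a_i\in\Zp$. This relation already holds over $E$, because $R_E\subseteq R_{E^s}$. For integers $a_{i,n}\equiv a_i\pmod{p^n}$, it says that $\prod f_i^{a_{i,n}}\in E^{p^n}$. As $E$ is a function field, $E^\times/k^\times$ is a free abelian group. So all the $a_i$ vanish.

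(d) \emph{We have $P\cap Q=0$.} Choose a finitely generated field $E_0$ with $E=E_0k$, which contains the $q_{ij}$ and over which $A$ is defined. The group $\operatorname{Gal}(E^s/E_0)$ acts on cocycles and fixes $Q$ pointwise. The cocycle $(c_{ij})$ is the difference of the two pullbacks of the canonical splitting of the connected-\'etale sequence over $\overline E$. So $P$ is a Galois quotient of $T_pA(\overline E)\otimes T_pA^\vee(\overline E)\otimes\Qp$. Take a Frobenius element at a closed point of a model of $E_0$ where $A$ has good ordinary reduction. Its eigenvalues on this space are products of two Weil numbers of weight $1$, so none of them is $1$. Hence $P$ has no non-zero invariants.

Facts (b) and (c) give $r\ge h(S)$. Now apply Theorem \ref{fields} to $E^s\subseteq L^s$ and to the family formed by the $c_{ij}$ and the $\kappa(q_{ij})$. We obtain
\[
h(Z)+r-h(S)\le\trdeg_kE-\dim S.
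\]
If $S$ is a branch of $Z$, then $h(S)=h(Z)$ and $\dim S=\dim Z$. The last assertion follows, since $E=k(Z)(f_1,\dots,f_r)$.
\end{proof}

\end{document}
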